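\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathbb U}
\newcommand{\F}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}

\title[Gliding, localization and diffusion]{Perfect matchings with one vacancy: gliding, localization and diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A site left uncovered by an otherwise perfect matching of the square grid is called a vacancy. It moves when an adjacent dimer slides into it lengthwise. In 2007 Bouttier, Bowick, Guitter and Jeng predicted that, in a large uniformly random configuration, the probability that a single vacancy can reach exactly $s$ sites decays like $s^{-9/8}$. We prove that this probability is asymptotic to a positive constant times $s^{-9/8}$. The proof is built on gliding, the move that Byun and Ciucu used to extend Temperley's bijection. Gliding lets us relocate the vacancy without changing the measure, and it splits the number of accessible sites into conditionally independent summands.

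We also show that the mean square displacement of the vacancy at time $t$ has order $t^{7/13}$. This confirms a second prediction of the same authors.
\end{abstract}

\maketitle

\section{Introduction}

The perfect matchings of a rectangular grid with an even number of vertices were counted in 1961 by Kasteleyn \cite{Kas} and by Temperley and Fisher \cite{TF}. If both sides of the grid are odd, one vertex, the \emph{vacancy}, has to stay uncovered. Temperley \cite{T} found that when the vacancy is at a corner, the matchings correspond to the spanning trees of a grid twice as coarse. This can be read as a statement about a sliding puzzle. A dimer\footnote{A dimer is an edge of the matching.} that points at the vacancy can be pushed into it, and such moves can bring the vacancy to every vertex of the coarse grid.

A vacancy in the middle of the grid behaves differently, because the dimers can lock it in. Bouttier, Bowick, Guitter and Jeng \cite{BBGJ} studied the probability $p(s)$ that, in the limit of a large grid, it can reach exactly $s$ sites. From numerical evaluation of determinants, scaling arguments and simulations, they predicted that $p(1)=\frac{57}{4}-10\sqrt2$, that the boundary of a grid of side $n$ is accessible with probability of order $n^{-1/4}$, and that
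\begin{equation}\label{pred}
p(s)\ \propto\ s^{-9/8}\qquad(s\to\infty).
\end{equation}
Thus the vacancy should be localized, but in a region of infinite expected size. They also predicted that its diffusion exponent is $7/8$ times that of random walk on the uniform spanning tree.

The first two predictions concern ratios of determinants, and they are understood. Poghosyan, Priezzhev and Ruelle \cite{PPR} computed $p(1)$ and related quantities by means of Toeplitz determinants. The exponent $1/4$ is contained in estimates for random walk loops due to Lawler \cite{La} and to Bene\v s, Lawler and Viklund \cite{BLV}. We know of no earlier proof of the other two predictions. The exponent $1/4$ says how far the accessible region extends, whereas \eqref{pred} prescribes the exact area of a region with a fractal boundary.

Our starting point is the \emph{gliding} construction of Byun and Ciucu \cite{BC}. They follow a dimer, continue straight ahead, and repeat. A parity argument restricts the paths obtained, and shifting the matching along these paths carries removed vertices from one place to another. In \cite{BC} the removed vertices are on the boundary. We apply the same operations to a vertex in the bulk. Shifting along one gliding path shows that the vacancy is uniformly distributed in the region accessible to it. Gliding from all the vertices of a coarse system of lines leaves independent uniform spanning trees in the cells between the lines.

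The paper has three parts. In the first, Sections 2--4, we state the results, set up the gliding bijection, and prove that away from the vacancy our measure is uniformly absolutely continuous with respect to the uniform spanning tree, under any conditioning on the surroundings (Lemma \ref{ac}).

In the second part, Sections 5 and 6, we find the tail of the size of the accessible region and bound its Fourier transform. Together these give \eqref{pred} (see Theorem \ref{main}). Passing from an integral to a local limit theorem by conditional independence is an idea that goes back to Dobrushin and Tirozzi \cite{DT}.

The third part, Section 7, determines the diffusion exponent (see Theorem \ref{diff}). Section 8 lists some questions that remain.

\section{The localization theorem and three related results}

Throughout, $|x|$ is the supremum norm on $\mathbb R^2$, $B(x,r)=\{y:|y-x|\le r\}$, and $o$ is the origin. The letters $c,C$ denote positive constants that may change from line to line.

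Let $G_n$ be the grid graph on $\Z^2\cap B(o,n)$, and $H_n$ the grid graph on $(\frac12\Z)^2\cap B(o,n)$. The vertices of $H_n$ are the vertices, the edge midpoints and the face centers of $G_n$. Let $\PP_n$ be the uniform measure on the perfect matchings of $H_n\setminus o$.

Suppose that the vacancy is at $x$, that $u$ is a unit coordinate vector, and that a dimer covers $x+\frac u2$ and $x+u$. A \emph{slide} moves this dimer onto $x$ and $x+\frac u2$, so that the vacancy goes to $x+u$. The \emph{cage} $W$ is the set of sites that the vacancy can reach from $o$ by slides. Put
\[
S=\#W,\qquad \rho=\sup_{x\in W}|x|,\qquad p(s)=\lim_{n\to\infty}\PP_n(S=s).
\]
We show in Section 3 that there is a limiting measure $\PP$, under which $W$ is almost surely finite and $\PP(S=s)=p(s)$. The next two results will imply the localization theorem.

\begin{thm}\label{tail}
There is a constant $\kappa\in(0,\infty)$ such that $\PP(S\ge s)\sim\kappa s^{-1/8}$ as $s\to\infty$.
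\end{thm}

\begin{thm}\label{fourier}
Let $\chi$ be a smooth function supported in $[\frac12,2]$, and let $\Phi_R(\tau)=\E[\chi(S/R^2)e^{i\tau S}]$. Then for all $R\ge1$ and $|\tau|\le\pi$,
\[
|\Phi_R(\tau)|\le C_\chi R^{-1/4}(1+R^2|\tau|)^{-2}.
\]
\end{thm}

\begin{thm}\label{main}
As $s\to\infty$, we have $p(s)\sim\frac\kappa8\,s^{-9/8}$.
\end{thm}

\begin{proof}
Choose $\chi$ with $\chi(1)=1$, and let $R=\sqrt s$. By Fourier inversion on $\Z$,
\[
s^{9/8}p(s)=\frac1{2\pi}\int_{-\pi R^2}^{\pi R^2}R^{1/4}\Phi_R(\xi/R^2)\,e^{-i\xi}\,d\xi .
\]
For fixed $\xi$, Theorem \ref{tail} gives
\[
R^{1/4}\Phi_R(\xi/R^2)\longrightarrow\int\chi(y)e^{i\xi y}\,\frac\kappa8\,y^{-9/8}\,dy .
\]
Theorem \ref{fourier} justifies dominated convergence. By Fourier inversion on $\mathbb R$, the limit of $s^{9/8}p(s)$ is the value of $\frac\kappa8\chi(y)y^{-9/8}$ at $y=1$.
\end{proof}

Now let every available slide be performed at rate one, and let $X_t$ be the position of the vacancy at time $t$. The expectation below is over both the matching and the slides.

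\begin{thm}\label{diff}
For all large $t$ we have $c\,t^{7/13}\le\E|X_t|^2\le C\,t^{7/13}$.
\end{thm}

{\it Remark $1$.} By work of Barlow and Masson \cite{BM} (see also \cite{BCK}), the squared displacement of random walk on the uniform spanning tree of $\Z^2$ has exponent $8/13$. The ratio of the two exponents is $7/8$, as predicted in \cite{BBGJ}.

\section{Gliding around a vacancy}

Let $\mu$ be a perfect matching of $H_n\setminus o$. Each vertex $x\ne o$ of $G_n$ is matched to the midpoint of an edge $\{x,y\}$. To \emph{glide} from $x$ is to follow this dimer and continue to $y$. We record this by an arrow from $x$ to $y$, and following the arrows gives the \emph{gliding path} of $x$. We glide in the same way from the face centers, along the dual graph, in which the unbounded face is a vertex $\partial$.

Let $T$ and $F$ be the sets of primal and dual edges that carry an arrow, with orientations forgotten. Every midpoint is covered once, so $F$ consists of the duals of the edges not in $T$. The following extension of Temperley's bijection is from \cite{BBGJ}. We include a proof by gliding.

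\begin{thm}[{\sc Bouttier, Bowick, Guitter and Jeng}]\label{web}
{\rm(a)} A set $T$ of edges of $G_n$ arises in this way if and only if it satisfies the following equivalent conditions.
\begin{enumerate}
\item[(i)] The component of $o$ in $T$ is a tree. Each other component has exactly one cycle, and this cycle surrounds $o$.
\item[(ii)] The component of $\partial$ in $F$ is a tree. Each other component has exactly one cycle, and this cycle surrounds $o$.
\end{enumerate}
In that case $T$ and $F$ have the same number $k$ of cycles, and they arise from $4^k$ matchings, one for each orientation of the $2k$ cycles.

{\rm(b)} Slides do not change $T$, and a vacancy at $x$ can move to $y$ in one slide exactly when $\{x,y\}\in T$. In particular, $W$ is the vertex set of the component of $o$ in $T$.
\end{thm}

\begin{proof}
Every vertex other than $o$ and $\partial$ has one outgoing arrow. So the components of $o$ and $\partial$ are trees, and each other component has one cycle. The vertices of $H_n$ on such a cycle are matched among themselves, and the number of those strictly inside is odd \cite[Lemma 6.1]{BC}. Hence the cycle surrounds $o$.

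Assume (i), with $k$ cycles. By planar duality $F$ has $k$ independent cycles, and one component in each of the $k+1$ regions cut out by the cycles of $T$. Each region not containing $\partial$ lies between two different components of $T$, so it contains a cycle of $F$ that separates them. This gives (ii), and the converse is symmetric. Given orientations of the cycles, orient all other edges towards $o$, $\partial$ or a cycle. The initial halves of the arrows then form the required matching.

Finally, a slide reverses one arrow that points at the vacancy. All edges of $T$ at the vacancy point at it, which proves (b).
\end{proof}

If $F$ has a cycle, we call its innermost cycle the \emph{wall} and denote it by $\Gamma$. The cage consists of the points of $\Z^2$ inside $\Gamma$, and $S$ is the area enclosed by $\Gamma$.

We next let $n\to\infty$. For a symmetric operator $0\le K\le1$ on $\ell^2(E)$, let $\mathbf P^K$ be the determinantal measure on subsets of $E$ with kernel $K$. If $K\le K'$, then $\mathbf P^{K'}$ stochastically dominates $\mathbf P^K$ \cite{Ly,BBL}. A monotone coupling then gives, for every event $\mathcal A$ that depends only on $E'\subset E$,
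\begin{equation}\label{tv}
|\mathbf P^{K'}(\mathcal A)-\mathbf P^K(\mathcal A)|\le\sum_{e\in E'}(K'-K)(e,e).
\end{equation}

Let $D$ be a finite set of vertices of the dual lattice. Discard the dual edges with no endpoint in $D$, and identify all dual vertices outside $D$ to one vertex $\partial$. Let $\PP_D$ be the probability measure on the spanning subgraphs $F$ that satisfy (ii), with weights proportional to $4^k$. As before, $T$ is the set of primal edges whose duals are not in $F$. When $D$ is the set $D_n$ of face centers of $G_n$, this is the law of $F$ under $\PP_n$.

Let $\sigma(e)=-1$ if the dual edge $e$ crosses a fixed coordinate half-axis, and $\sigma(e)=1$ otherwise. Orient dual edges up or to the right, and put $\nabla^\sigma u(e)=u(e^+)-\sigma(e)u(e^-)$. Restrict $\nabla^\sigma$ to functions supported in $D$, and call its range $V(D)$. Its maximal minors are $\pm2^k$ for the subgraphs satisfying (ii) and $0$ for the others \cite{Fo,Ke}. By the Cauchy--Binet formula, $\PP_D$ is determinantal, with kernel the orthogonal projection onto $V(D)$.

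As $D$ exhausts the lattice, these projections increase to the projection onto the closure $V$ of $\bigcup_DV(D)$. Hence $\PP_D$ increases stochastically to a limit $\PP$, which does not depend on the exhaustion. Under $\PP$ we define $W$ as the component of $o$ in $T$. The event $S=s$ is local, so $\PP(S=s)=p(s)$.

Shifting along gliding paths gives the following mass transport principle, in the sense of \cite{AL}.

\begin{lemma}\label{mtp}
Let $f(T,x,y)\ge0$ be invariant under simultaneous translation of its arguments. Then
\[
\E\sum_{x\in W}f(T,o,x)=\E\sum_{x\in W}f(T,x,o).
\]
\end{lemma}

\begin{proof}
Let $\PP^x$ be the translate of $\PP$ by $x$. It is the limit of the laws obtained from the matchings of $H_n\setminus x$. Let $e=\{x,y\}$ be an edge. The slide along $e$ preserves $T$, and it is a bijection between the matchings of $H_n\setminus x$ and of $H_n\setminus y$ for which $e\in T$. So the two conditional laws of $T$ given $e\in T$ agree. Also $\PP^x(e\in T)=\PP^y(e\in T)$, by reflection. Thus $\PP^x$ and $\PP^y$ agree on subsets of the event $\{e\in T\}$.

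Applying this along each path from $o$ to $x$, we see that $\PP$ and $\PP^x$ agree on subsets of the event that $T$ joins $o$ to $x$. Translation by $-x$ now gives
\[
\E[f(T,o,x);\,x\in W]=\E[f(T,-x,o);\,-x\in W],
\]
and we sum over $x$.
\end{proof}

Let $q(D)$ be the $\PP_D$-probability that $F$ has no cycle. It is the ratio of the determinants of the ordinary and the $\sigma$-twisted Dirichlet Laplacians on $D$. Expanding their logarithms gives
\begin{equation}\label{loops}
q(D)=e^{-2m(D)},\qquad m(D)=\sum_\omega \frac{4^{-\operatorname{length}(\omega)}}{\operatorname{length}(\omega)},
\end{equation}
where $\omega$ runs over the rooted closed walks in $D$ with odd winding number about $o$.

We use the following theorem of Bene\v s, Lawler and Viklund \cite[Section 4]{BLV}. Let $D$ be simply connected and contain the dual vertices next to $o$. Let $r_D$ be the conformal radius, seen from one of these vertices, of the union of the unit squares centered at the points of $D$. Then, uniformly in $D$,
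\begin{equation}\label{blv}
e^{-2m(D)}=(c_0+o(1))\,r_D^{-1/4}\qquad(r_D\to\infty),
\end{equation}
where $c_0>0$ is an absolute constant.

For a dual cycle $\gamma$ around $o$, let $a(\gamma)$ be the area of its inside and $r(\gamma)$ the conformal radius of its inside seen from $o$. Let $D_\gamma$ be the set of dual vertices strictly inside $\gamma$, and put $q(\gamma)=q(D_\gamma)$.

\begin{lemma}\label{wall}
{\rm(a)} For $r\ge1$ we have $\PP(\rho\ge r)\le Cr^{-1/4}$ and $\PP_n(\rho\ge r)\le Cr^{-1/4}$. In particular, the wall exists $\PP$-almost surely.

{\rm(b)} If $\varphi(\gamma,F)\ge0$ does not depend on the edges strictly inside $\gamma$, then
\[
\E\,\varphi(\Gamma,F)=\E\sum_{\gamma\subset F}q(\gamma)\varphi(\gamma,F).
\]

{\rm(c)} We have $q(\gamma)=(c_0+o(1))\,r(\gamma)^{-1/4}$, uniformly as $\dist(o,\gamma)\to\infty$.
\end{lemma}

\begin{proof}
(a) We may take $r$ to be an integer. The event $\rho\ge r$ is decreasing in $F$ and depends only on the edges of $G_r$. Its probability is therefore at most $\PP_r(\rho\ge r)=q(D_r)$, and \eqref{blv} applies.

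(b) Given that $\gamma\subset F$, and given the edges outside $\gamma$, the edges inside have law $\PP_{D_\gamma}$. This is clear under $\PP_n$ and passes to the limit. The cycle $\gamma$ is the wall exactly when there is no cycle inside it.

(c) Only the component $D$ of $D_\gamma$ next to $o$ contains walks that wind around $o$, and it is simply connected. Its union of squares lies inside $\gamma$ and has its boundary within distance $1$ of $\gamma$. The Beurling and Koebe estimates give $r_D/r(\gamma)=1+O(\dist(o,\gamma)^{-1/2})$, and \eqref{blv} applies again.
\end{proof}

\section{A comparison with the uniform spanning tree}

Let $\U$ be the law of $(T,F)$ when $T$ is the uniform spanning tree of $\Z^2$ and $F$ is its dual. Then $F$ is determinantal, and its kernel is the projection onto the closed span of the gradients of finitely supported functions \cite{BLPS,Ly}. We say that an event \emph{lives in} a set if it is determined by the edges whose midpoints are in that set. Standard facts about discrete harmonic functions, used below, can be found in \cite{LL}.

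\begin{lemma}\label{ac}
For every $\varepsilon>0$ there is $\eta>0$ with the following property. Let $r\ge10$ and $o\notin B(x,3r)$. If $\mathcal A$ lives in $B(x,r)$ and $\U(\mathcal A)\le\eta$, then
\[
\PP(\mathcal A\cap\mathcal B)\le\varepsilon\,\PP(\mathcal B)
\]
for every event $\mathcal B$ that lives in the complement of $B(x,3r)$. The same holds for $\PP_D$ if $D$ contains all dual vertices of $B(x,3r)$.
\end{lemma}

\begin{proof}
It suffices to treat $\PP_D$. Let $J$ be a square subgrid of the dual lattice whose convex hull lies between $B(x,2r)$ and $B(x,3r)$. Choose the half-axis that defines $\sigma$ so that it misses $J$. In $\ell^2(E(J))$, let $V_f$ be the space of all gradients, and $V_w$ the space of gradients of functions that vanish on the boundary of $J$. Then $\mathcal H=V_f\ominus V_w$ consists of the gradients of the functions harmonic in the interior of $J$.

Condition on all edges outside $J$. For a projection kernel, conditioning an edge to be present restricts the subspace to the vectors that vanish on that edge. Conditioning it to be absent deletes that coordinate \cite[Section 6]{Ly}. So the conditional law has as its kernel the projection $K_1$ onto some space $V'$ with $V_w\subset V'\subset V_f$. Let $K$ be the kernel of $\U$ compressed to $E(J)$. It equals $1$ on $V_w$ and $0$ on $V_f^\perp$.

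\smallskip
{\bf Step 1.} \emph{There is an absolute constant $b>0$ such that $b\le K\le1-b$ on $\mathcal H$.}

After subtraction of its mean, a function on a square grid extends to a finitely supported function on the lattice with at most $C$ times its Dirichlet energy. To see this, reflect it across the sides, multiply by a cutoff, and use the Poincar\'e inequality. Let $g=\nabla u\in\mathcal H$, and let $\tilde u$ be such an extension of $u$. Then
\[
\langle Kg,g\rangle\ge\langle g,\nabla\tilde u\rangle^2/\|\nabla\tilde u\|^2\ge\|g\|^2/C .
\]
The harmonic conjugate of $u$ is defined on a primal square grid with pendant edges attached. Extend it from that square in the same way, and correct the values at the pendant vertices, which costs at most $C\|g\|^2$. Its rotated gradient agrees with $g$ on $E(J)$ and is orthogonal to all gradients. The same computation gives $\langle(1-K)g,g\rangle\ge\|g\|^2/C$.

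\smallskip
{\bf Step 2.} \emph{Let $Y_0,Y_1\subset\mathcal H$ be orthogonal subspaces of total dimension $j$. There is a kernel $K_2$, equal to $1$ on $V_w\oplus Y_1$ and to $0$ on $V_f^\perp\oplus Y_0$, such that $\mathbf P^K\ge(b/2)^j\,\mathbf P^{K_2}$.}

Let $v\in\mathcal H$ be a unit vector. Put $w=Kv/\langle Kv,v\rangle^{1/2}$ and $K^{(a)}=K+a\,ww^{\mathsf T}$. Since $\|w\|\le1$ and $ww^{\mathsf T}\le K$, we have $0\le K^{(a)}\le1$ for $-1\le a\le b$. The perturbation has rank one, so all minors, and hence all probabilities, are affine in $a$. Therefore
\[
\mathbf P^K=\frac b{1+b}\,\mathbf P^{K^{(-1)}}+\frac1{1+b}\,\mathbf P^{K^{(b)}}\ge\frac b2\,\mathbf P^{K^{(-1)}} .
\]
We have $K^{(-1)}v=0$. For $g\in\mathcal H$ orthogonal to $v$,
\[
\langle K^{(-1)}g,g\rangle=\min_\alpha\,\langle K(g-\alpha v),g-\alpha v\rangle\in\big[\,b\|g\|^2,\,(1-b)\|g\|^2\,\big].
\]
So the bounds of Step 1 persist on $\mathcal H\ominus v$. The same operation applied to $1-K$ makes $v$ an eigenvector with eigenvalue $1$. Now run through orthonormal bases of $Y_0$ and $Y_1$.

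\smallskip
{\bf Step 3.} Let $E'$ be the set of dual edges with midpoint in $B(x,r)$, and let $0<\theta<1$. Choose $E''\subset E'$ of size at most $C\theta^{-2}$ such that each edge of $E'$ is within $\theta r$ of a parallel edge of $E''$. Project the vectors $1_e$, $e\in E''$, onto $V'\ominus V_w$ and onto $V_f\ominus V'$. Let $Y_1$ and $Y_0$ be the respective spans, and put $Y=\mathcal H\ominus(Y_0\oplus Y_1)$.

A unit vector $g\in Y$ vanishes on $E''$. Its horizontal and vertical parts are discrete harmonic functions. The mean value and gradient estimates give $|g(e)-g(e')|\le C|e-e'|/r^2$ for parallel edges $e,e'\in E'$. Hence $|g(e)|\le C\theta/r$ on $E'$, and the projection $\Pi_Y$ onto $Y$ satisfies
\[
\sum_{e\in E'}\Pi_Y(e,e)\le C\theta^2 .
\]
Let $\Pi$ be the projection onto $V_w\oplus Y_1$. Both $K_1$ and $K_2$ lie between $\Pi$ and $\Pi+\Pi_Y$. By \eqref{tv} and Step 2,
\[
\mathbf P^{K_1}(\mathcal A)\le\mathbf P^{K_2}(\mathcal A)+C\theta^2\le(2/b)^{C\theta^{-2}}\,\U(\mathcal A)+C\theta^2 .
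\]
Choose first $\theta$ and then $\eta$.
\end{proof}

For $a<b$, an \emph{$(a,b)$-passage at $x$} is a simple path that meets $B(x,a)$ and has both ends outside $B(x,b)$. A set is \emph{$(a,b)$-separated} if it contains no point at which both $T$ and $F$ have an $(a,b)$-passage. Note that if $|x|>b+2$, then any cycle around $o$ that meets $B(x,a)$ contains an $(a,b)$-passage at $x$.

Schramm \cite[Section 10]{S} proved that in every subsequential scaling limit of $\U$, the trunk\footnote{The trunk is the union of the limiting paths of the tree, with their endpoints removed.} and the dual trunk are almost surely disjoint. Moreover, they have zero area (see also \cite[Theorem 1.3]{BCK}). By compactness and translation invariance, these facts take the following discrete form. For all $\varepsilon,\eta>0$ there is $\delta\in(0,\varepsilon)$ such that, for all large $d$ and all $y$,
\begin{align}
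&\U\big(B(y,2d)\text{ is not $(\delta d,\varepsilon d)$-separated}\big)\le\eta,\label{s1}\\
&\U\big(F\text{ has a $(\delta d,\varepsilon d)$-passage at }y\big)\le\eta.\label{s2}
\end{align}
Write $A_M=A_M(R)=\{x:R/M\le|x|\le MR\}$.

\begin{cor}\label{sep}
Given $M\ge2$ and $\varepsilon,\eta>0$, there is $\delta>0$ such that the following holds for large $R$. The event that $A_M$ is not $(\delta R,\varepsilon R)$-separated has probability at most $\eta$. So does the event that $F$ has a $(\delta R,\varepsilon R)$-passage at a given point of $A_M$. This is true under $\PP$, under $\PP(\,\cdot\mid\rho\ge R/(3M))$, and under $\PP_D$ if $D$ contains the dual vertices of $A_{2M}$.
\end{cor}

\begin{proof}
We may decrease $\varepsilon$ to at most $1/(100M)$. Cover $A_M$ by a bounded number of squares $B(y,\varepsilon R)$ with $y\in A_M$, and apply \eqref{s1}, \eqref{s2} and Lemma \ref{ac}. The conditioning event lives in $B(o,R/(2M))$.
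\end{proof}

For an integer $d\ge10$, the lines $(d\Z\times\mathbb R)\cup(\mathbb R\times d\Z)$ cut the plane into closed squares, which we call \emph{cells}. The center of the cell $Q$ is denoted by $y_Q$.

\begin{lemma}\label{chain}
There is an absolute constant $\eta_0>0$ with the following property. Suppose that each cell $Q$ is declared good on an event that lives in $B(y_Q,3d)$ and has $\U$-probability at least $1-\eta_0$. For $r\ge100d$, let $\mathcal B_r$ be the event that $\rho\ge r$ and that some curve of diameter at least $r$ in $\{2r\le|x|\le50r\}$ meets fewer than $r/(10d)$ good cells. Then
\[
\PP(\mathcal B_r)\le Cr^{-1/4}e^{-cr/d},
\]
and the same holds under $\PP_n$ for $n\ge60r$.
\end{lemma}

\begin{proof}
Such a curve meets a chain of $L=\lfloor r/(2d)\rfloor$ distinct cells, in which consecutive cells share a side. There are at most $C(r/d)^24^L$ possible chains. At least half the cells of the chain are not good. Sorting their centers modulo $19d$, we find at least $L/800$ of them whose squares $B(y_Q,9d)$ are disjoint, and there are at most $2^L$ choices for this subset. These squares avoid $B(o,r+1)$, where the event $\rho\ge r$ lives.

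Let $\eta_0$ be given by Lemma \ref{ac} for $\varepsilon=16^{-800}$. Applying that lemma to one square at a time gives $\PP(\mathcal B_r)\le C(r/d)^2\,2^{-L}\,\PP(\rho\ge r)$. Now use Lemma \ref{wall}(a).
\end{proof}

\section{Proof of Theorem \ref{tail}}

We first show that the wall of a large cage is unlikely to pass close to the vacancy.

\begin{lemma}\label{local}
For every $a>0$,
\[
\lim_{M\to\infty}\limsup_{R\to\infty}R^{1/4}\,\PP(\rho\ge aR,\ \Gamma\not\subset A_M)=0 .
\]
\end{lemma}

\begin{proof}
By rescaling we may take $a=1$. The probability that $\Gamma$ leaves $B(o,MR)$ is at most $C(MR)^{-1/4}$. It remains to treat the case $\dist(o,\Gamma)\le R/M$.

Fix $\eta>0$. If $\rho\ge R$, then $T$ has a simple path from $o$ to distance $R$, and this path contains a point $x$ with $|x|=R/2$. If in addition $A_2$ is $(\delta R,R/10)$-separated, then $\Gamma$ avoids $B(x,\delta R)$. In that case the following event $\mathcal C$ occurs: at least $(\delta R/2)^2$ vertices of $W\cap B(o,R)$ are at distance at least $\delta R/2$ from $\Gamma$. By Corollary \ref{sep} and Lemma \ref{wall}(a), we can fix $\delta$ so that $\PP(\rho\ge R,\ \mathcal C^c)\le\eta R^{-1/4}$ for large $R$.

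Let each vertex of $W$ within $R/M$ of $\Gamma$ send unit mass to each vertex of $W$ that is within $R$ of it and at distance at least $\delta R/2$ from $\Gamma$. Lemma \ref{mtp} gives
\[
\Big(\frac{\delta R}2\Big)^2\,\PP\Big(\mathcal C,\ \dist(o,\Gamma)\le\frac RM\Big)\le\sum_{|u|\le R}\PP\Big(\dist(o,\Gamma)\ge\frac{\delta R}2,\ \dist(u,\Gamma)\le\frac RM\Big).
\]
For large $M$ only the terms with $|u|\ge\delta R/3$ are nonzero. The event in such a term implies that $\rho\ge\delta R/9$ and that $F$ has an $(R/M,\delta R/10)$-passage at $u$. By Corollary \ref{sep}, applied to $A_{3/\delta}$, its probability is at most $\eta_M(\delta R)^{-1/4}$ for large $R$, where $\eta_M\to0$ as $M\to\infty$. Let $R\to\infty$, then $M\to\infty$, and then $\eta\to0$.
\end{proof}

Next we replace the plane by an annulus. Let $D(M')$ be the set of dual vertices whose Euclidean norm is between $R/M'$ and $M'R$.

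\begin{lemma}\label{mix}
Fix $M$, and let $M'$ be large. For all large $R$ and every event $\mathcal A$ that lives in $A_M$,
\[
|\PP(\mathcal A)-\PP_{D(M')}(\mathcal A)|\le C_M/\log M' .
\]
\end{lemma}

\begin{proof}
Put $D=D(M')$. By \eqref{tv} it suffices to show that $g(e)^2\le C_M/(R^2\log M')$ for every unit vector $g\in V\ominus V(D)$ and every edge $e$ in $A_M$.

On a square circuit of length $\ell$ around $o$, the product of the signs $\sigma$ is $-1$. Going once around the circuit shows that $2|u(v)|\le\sum|\nabla^\sigma u|$ for each of its vertices $v$. Hence
\begin{equation}\label{poin}
\sum u^2\le\ell^2\sum(\nabla^\sigma u)^2,
\end{equation}
with all sums taken along the circuit. In particular, $g=\nabla^\sigma u$ for some function $u$.

There are at least $c\log M'$ dyadic square shells in $D$ on each side of $A_{2M}$. So on each side there is one that carries, together with its two neighbors, at most $C/\log M'$ of $\|g\|^2$. Let $\phi$ equal $1$ between these two shells and fall linearly to $0$ across them. Then $\nabla^\sigma(\phi u)\in V(D)$, so
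\[
0=\langle g,\nabla^\sigma(\phi u)\rangle=\sum_e\phi(e^+)g(e)^2+\sum_eg(e)\sigma(e)u(e^-)\big(\phi(e^+)-\phi(e^-)\big).
\]
By \eqref{poin} and the Cauchy--Schwarz inequality, the last sum is $O(1/\log M')$. Therefore the sum of $g^2$ over $A_{2M}$ is $O(1/\log M')$ as well. After a local change of signs, $u$ is harmonic in $D$. The mean value inequality now gives the bound on $g(e)^2$.
\end{proof}

On the annulus we use a theorem of Berestycki, Laslier and Ray \cite{BLR}, which extends work of Kassel and Kenyon \cite{KK}. They consider wired oriented spanning forests all of whose cycles are noncontractible, weighted by $2$ to the number of cycles of the dual forest. A forest with $k$ cycles has $2^k$ orientations, and its dual has $k+1$ cycles. So, with orientations forgotten, their measure is $\PP_{D(M')}$.

Their theorem states that, for fixed $M'$, the forest $F/R$ converges in law in the Schramm topology as $R\to\infty$. We need only one feature of this topology. If two forests are close, then each arc of a cycle of one is close in Hausdorff distance to a simple path of the other, and their endpoints are close.

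Fix a bounded Lipschitz function $f\ge0$ on $[0,\infty)$ that vanishes near $0$. Let $g_M$ be a function of curves with values in $[0,1]$ that is Lipschitz in the Hausdorff metric, equals $1$ on curves contained in $A_M(1)$, and vanishes on curves not contained in $A_{2M}(1)$. Put
\[
\Psi_R=\sum_{\gamma\subset F}\big(r(\gamma)/R\big)^{-1/4}f\big(a(\gamma)/R^2\big)\,g_M(\gamma/R).
\]

\begin{lemma}\label{conv}
The expectation $\E\Psi_R$ has a finite limit as $R\to\infty$.
\end{lemma}

\begin{proof}
Put $\varepsilon_0=1/(100M)$. Any two cycles of $F$ have a cycle of $T$ between them. So if $A_{3M}$ is $(\delta R,\varepsilon_0R)$-separated, then distinct cycles of $F$ in $A_{3M}$ are more than $\delta R$ apart. All these cycles cross the positive horizontal axis. Their number $N$ is therefore tight as $R\to\infty$, under each measure to which Corollary \ref{sep} applies for $A_{3M}$.

\smallskip
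{\bf Uniform integrability.} If $N\ge2j$, then at least half of the $N$ cycles have at least $j$ of the others outside them. For $\gamma\subset A_{3M}$ we have $q(\gamma)\ge c_MR^{-1/4}$. Hence Lemma \ref{wall} gives
\[
\E[N;\,N\ge2j]\le C_MR^{1/4}\,\PP(\Gamma\subset A_{3M},\ N>j)\le C_M\,\PP\big(N>j\mid\rho\ge R/(9M)\big).
\]
The upper limit of the right side as $R\to\infty$ tends to $0$ as $j\to\infty$. Since $\Psi_R\le C_MN$, it remains to prove that $\Psi_R$ converges in law. By Lemma \ref{mix}, it is enough to do this under $\PP_{D(M')}$ for each large fixed $M'$.

\smallskip
{\bf Convergence in law.} We show that the laws form a Cauchy family. Take large $R$ and $R'$, and rescale the two configurations $(T,F)$ and $(T',F')$ by $1/R$ and $1/R'$. Choose $j$ large, then $\varepsilon$ small, then $\delta$ small. By Corollary \ref{sep} and \cite{BLR}, the configurations can be coupled so that the following hold with probability close to $1$.
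\begin{enumerate}
\item[(1)] Each of $F,F'$ has at most $j$ cycles in $A_{3M}$, and these are more than $4\varepsilon$ apart.
\item[(2)] The $2\varepsilon$-neighborhoods of these cycles have area at most $j^{-2}$.
\item[(3)] In both configurations, $A_{3M}$ is $(\delta,\varepsilon)$-separated.
\item[(4)] The Schramm distance between $F$ and $F'$ is less than $\delta/2$.
\end{enumerate}
For (2), integrate the bound on the probability of a passage at a given point of $A_{4M}$, and use Markov's inequality.

Let $\gamma\subset A_{2M}$ be a cycle of $F$, and let $x\in\gamma$. By (4), $F'$ has a $(\delta,\varepsilon)$-passage at $x$. By (3), $T'$ has none. Also $T'$ has no cycle in $B(x,2\varepsilon)$. By planar duality, any two dual vertices in $B(x,\delta)$ are therefore joined by $F'$ within $B(x,2\varepsilon)$.

Cut $\gamma$ into arcs of diameter at most $\delta/2$, and join the vertices of $F'$ nearest to consecutive cut points in this way. We obtain a closed walk in $F'$ that is homotopic to $\gamma$ within the $2\varepsilon$-neighborhood of $\gamma$. It winds once around $o$, so it contains the unique cycle $\gamma'$ of its component, and it has the same winding numbers as $\gamma'$. Thus $\gamma'$ lies in that neighborhood, and outside the neighborhood the insides of $\gamma$ and $\gamma'$ agree.

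The same construction applied to $\gamma'$ returns $\gamma$, by (1). So the cycles that contribute to $\Psi_R$ or to $\Psi_{R'}$ are paired, with partners at Hausdorff distance at most $2\varepsilon$. The areas of partners differ by at most $j^{-2}$. Their conformal radii differ by at most $C_M\sqrt\varepsilon$, by the Beurling estimate. Hence $|\Psi_R-\Psi_{R'}|\le C_M\,j\,(j^{-2}+\sqrt\varepsilon)$, which is as small as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
By Lemma \ref{wall}(b) and (c),
\[
R^{1/4}\,\E\big[f(S/R^2)\,g_M(\Gamma/R)\big]=(c_0+o(1))\,\E\Psi_R ,
\]
and this converges by Lemma \ref{conv}. Since $S\le(2\rho+1)^2$, Lemma \ref{local} allows us to remove $g_M$ by letting $M\to\infty$. So $R^{1/4}\E f(S/R^2)$ has a finite limit for every $f$ as above. By monotonicity, $R^{1/4}\PP(S\ge aR^2)$ then converges for all but countably many $a>0$. Convergence for a single $a$ says that $s^{1/8}\PP(S\ge s)$ has a finite limit $\kappa$.

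To see that $\kappa>0$, let $D$ be the set of dual vertices with $R<|x|<4R$. Consider a walk started at a dual vertex with $2R\le|x|\le3R$, with an even number of steps between $R^2$ and $2R^2$. By the local limit theorem and the invariance principle for bridges, with probability at least $cR^{-2}$ it is closed, stays in $D$ and winds once around $o$. Summing over roots and lengths in \eqref{loops} gives $m(D)\ge c$.

By stochastic domination, $F$ has a cycle in $D$ with $\PP$-probability at least $1-q(D)\ge c$. Such a cycle encloses area at least $R^2$. Lemma \ref{wall}(b) and (c) now give $\PP(S\ge R^2)\ge cR^{-1/4}$.
\end{proof}

\section{Proof of Theorem \ref{fourier}}

In this section we work under $\PP_n$, where $n$ is a large multiple of the cell size $d$. Call a vertex of $G_n$ \emph{black} if it is in $W$, and \emph{white} otherwise. A \emph{grid vertex} is one on the boundary of a cell.

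Glide from every grid vertex, and call the vertices visited \emph{explored}. Let $\F$ be generated by the set of explored vertices and their arrows. Every cycle of $T$ surrounds $o$, so it meets the coordinate axes and is explored. It follows that every gliding path reaches a grid vertex. In particular, each vertex has the color of some vertex on the boundary of its cell.

By Theorem \ref{web}, the probability of a configuration of primal arrows depends only on its number of cycles. So, given $\F$, the remaining arrows form a uniform spanning tree of $G_n$ with the explored vertices wired together. They are independent in different cells, and they can be sampled by Wilson's algorithm (see \cite{BLPS}). The colors of the explored vertices are known from $\F$. Thus, given $\F$,
\begin{equation}\label{sum}
S=\text{constant}+\sum_QS_Q ,
\end{equation}
where $S_Q$ is the number of unexplored black vertices in the cell $Q$, and the $S_Q$ are independent.

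Let $\delta>\delta'>0$. Call a cell \emph{mixed} if it contains a square $B(x,\delta d)$ without explored vertices such that $B(x,\delta d/16)$ contains two squares of side $2\delta'd$, one all black and one all white. Let $N$ now denote the number of mixed cells. Let $\mathcal G\in\F$ be the event that some grid vertex outside $B(o,R/4)$ is black and some grid vertex in $B(o,2R)$ is white.

\begin{lemma}\label{many}
There are absolute constants $\delta,\delta',d_0$ such that, for $d\ge d_0$, $R\ge2000d$ and large $n$,
\[
\PP_n\big(\mathcal G,\ N<R/(1600d)\big)\le CR^{-1/4}e^{-cR/d}.
\]
\end{lemma}

\begin{proof}
Declare the cell $Q$ good if the following three conditions hold.
\begin{enumerate}
\item[(1)] $F$ has no $(\varepsilon d,d/10)$-passage at any of the eight points where the grid lines meet the boundary of $B(y_Q,3d/4)$.
\item[(2)] $B(y_Q,2d)$ is $(\delta d,\varepsilon d)$-separated.
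\item[(3)] $B(y_Q,2d)$ is $(\delta'd,\delta d/100)$-separated.
\end{enumerate}
By \eqref{s1} and \eqref{s2} we can choose $\varepsilon<1/10$, $\delta<\varepsilon$, $\delta'<\delta/100$ and $d_0\ge100/\delta'$, in this order, so that Lemma \ref{chain} applies for $d\ge d_0$.

Suppose that $\Gamma$ meets a good cell $Q$ with $o\notin B(y_Q,9d)$. We claim that one of the eight cells around $Q$ is mixed. The wall meets the boundary of $B(y_Q,3d/4)$ at some point $x$. By (1), $B(x,\varepsilon d)$ lies in the interior of one of these eight cells. By (2), $T$ has no $(\delta d,\varepsilon d)$-passage at $x$. An explored vertex in the interior of a cell lies on a simple path of $T$ between two grid vertices. Hence $B(x,\delta d)$ has no explored vertex.

There are a black and a white vertex within distance $1$ of $x$. Their gliding paths end at $o$ or go around it, so they leave $B(y_Q,3d)$. Let $x_1$ and $x_2$ be the first points of these paths at distance $\delta d/20$ from $x$. Then $T$ has a $(\delta'd,\delta d/100)$-passage at each $x_i$. By (3), $\Gamma$ avoids both squares $B(x_i,\delta'd)$. So one of them is all black and the other all white, which proves the claim.

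Put $r=R/20$. On $\mathcal G$ we have $\rho\ge r$, and $\Gamma$ has a point $y$ with $5r\le|y|\le40r$. Consider an arc of $\Gamma$ from $y$ to its first visit to the boundary of $B(y,r)$. Unless $\mathcal B_r$ occurs, this arc meets at least $r/(10d)$ good cells, and then $N\ge r/(80d)$. Lemma \ref{chain} completes the proof.
\end{proof}

\begin{lemma}\label{cell}
Let $0<|\tau|\le\pi$ and $d=\max(d_0,\lfloor|\tau|^{-1/2}\rfloor)$. There is an absolute constant $c_1\in(0,1)$ such that, whenever $|\tau'-\tau|\le|\tau|/2$,
\[
\big|\E_n[e^{i\tau'S_Q}\mid\F]\big|\le1-c_1\,\PP_n(Q\text{ is mixed}\mid\F).
\]
\end{lemma}

\begin{proof}
All probabilities in this proof are conditional on $\F$.

\smallskip
{\bf Low frequencies.} Suppose that $|\tau|\le d_0^{-2}$. Let $h(v)$ be the probability that random walk from $v$ first hits the explored set at a white vertex. By Wilson's algorithm, this is the probability that $v$ is white.

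Let $u,v$ be unexplored vertices of $Q$, and sample first the branch $\beta$ from $u$ to the explored set. If $u$ is black, then so is all of $\beta$, and the probability that $v$ is white drops to some $h_\beta(v)\le h(v)$. Therefore
\begin{equation}\label{cov}
\operatorname{Cov}(1_{u\in W},1_{v\in W})=\E_n\big[h(v)-h_\beta(v);\ u\in W\big]\ge0 .
\end{equation}

Call the pair $(u,v)$ \emph{deep} if $B(u,\delta d/2)$ has no explored vertex and $|u-v|\le\delta d/8$. For a deep pair, with probability at least $c$ the walk from $v$ closes a loop around $u$ before leaving $B(u,\delta d/4)$. It then hits $\beta$ inside that square. By the Harnack inequality, $h\ge c\,h(v)$ on that square. So $h(v)-h_\beta(v)\ge c\,h(v)\ge c\,h_\beta(v)$, and the covariance in \eqref{cov} is at least $c\,\PP_n(u\in W,\ v\notin W)$.

A mixed cell has at least $(\delta'd)^4$ deep pairs with $u$ black and $v$ white. Summing over all pairs gives
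\[
\operatorname{Var}S_Q\ge c\,d^4\,\PP_n(Q\text{ is mixed}).
\]
Let $S_Q'$ be an independent copy of $S_Q$. Since $|S_Q-S'_Q|\le d^2$ and $\frac18\le|\tau'|d^2\le\frac32$, we obtain
\[
1-|\E_ne^{i\tau'S_Q}|^2=\E_n\big[1-\cos\tau'(S_Q-S_Q')\big]\ge c\,\tau'^2\operatorname{Var}S_Q\ge c\,\PP_n(Q\text{ is mixed}).
\]

\smallskip
{\bf High frequencies.} Otherwise $d=d_0$ and $d_0^{-2}/2\le|\tau'|\le3\pi/2$. Every possible value of $S_Q$ has probability at least $4^{-d_0^2}$. So it suffices to show that if $Q$ can be mixed, then $S_Q$ can take two consecutive values.

If $Q$ can be mixed, some connected component $Z$ of its unexplored vertices is adjacent to explored vertices of both colors. One possible outcome is that all of $Z$ is black. Among the vertices of $Z$ with a white explored neighbor, choose $v$ farthest from the black explored vertices, with distance measured through $Z$.

We claim that every component $Z'$ of $Z\setminus v$ has a black explored neighbor. The finite set $Z'$ has more than one outside neighbor, and all of these except $v$ are explored. If none were black, then $Z'$ would contain a vertex with a white explored neighbor, and this vertex would be farther from black than $v$ is. This contradiction proves the claim. So it is also possible that $v$ is the only white vertex of $Z$. The other components are independent of $Z$, and the proof is complete.
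\end{proof}

\begin{proof}[Proof of Theorem \ref{fourier}]
Lemma \ref{wall}(a) gives $|\Phi_R(\tau)|\le CR^{-1/4}$, which suffices when $R^2|\tau|$ is bounded. With $d$ as in Lemma \ref{cell}, we may therefore assume that $R\ge2000d$.

Let $|\tau'-\tau|\le|\tau|/2$. By \eqref{sum}, Lemma \ref{cell} and conditional independence,
\[
\big|\E_n[e^{i\tau'S}\mid\F]\big|\le\prod_Q\big(1-c_1\PP_n(Q\text{ is mixed}\mid\F)\big)=\E_n\big[(1-c_1)^N\mid\F\big].
\]
Since $\mathcal G\in\F$ and $\PP_n(\mathcal G)\le CR^{-1/4}$, Lemma \ref{many} yields
\begin{equation}\label{decay}
\big|\E_n[e^{i\tau'S};\,\mathcal G]\big|\le CR^{-1/4}e^{-cR/d}\le CR^{-1/4}e^{-cR\sqrt{|\tau|}} .
\end{equation}

If $R^2/2\le S\le2R^2$, then there are a black vertex outside $B(o,R/3)$ and a white vertex in $B(o,R)$. Each has the color of a grid vertex within distance $d$, so $\mathcal G$ occurs. Writing $\chi(y)=\int\hat\chi(\xi)e^{i\xi y}\,d\xi$, we get
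\[
\E_n\big[\chi(S/R^2)e^{i\tau S}\big]=\int\hat\chi(\xi)\,\E_n\big[e^{i(\tau+\xi/R^2)S};\,\mathcal G\big]\,d\xi .
\]
For $|\xi|\le R^2|\tau|/2$ use \eqref{decay}. For the other $\xi$ use the bound on $\PP_n(\mathcal G)$ and the rapid decay of $\hat\chi$. Finally, let $n\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{diff}}

By Theorem \ref{web}(b), $X$ is the random walk on the tree $W$ that crosses each edge at rate one. Put $R=t^{4/13}$ and $d=\lceil10R\rceil$. Write $B_T(x,\ell)$ for a ball in the graph distance of $T$.

We use the uniform distance and volume estimates of Barlow, Croydon and Kumagai \cite[Section 2]{BCK} in the following form. For every $\eta>0$ there are $\theta,\theta'\in(0,1)$ such that, for large $R$ and with $\U$-probability at least $1-\eta$, every vertex $x$ of a given square of side $60R$ satisfies
\begin{equation}\label{vol}
B_T(x,\ell)\subset B(x,R/2)\quad\text{and}\quad\#B_T(x,\ell/4)\ge\theta'R^2,\qquad\text{where }\ell=\theta R^{5/4}.
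\end{equation}
Take $\eta=\eta_0$, and declare the cell $Q$ good if \eqref{vol} holds for all vertices of $B(y_Q,2d)$. This event lives in $B(y_Q,3d)$, so Lemma \ref{chain} applies.

Call an edge $e$ of $T$ \emph{long} if it lies on a simple path of $T$ with both ends outside $B(e,R)$. Here an edge is identified with its midpoint.

\begin{lemma}\label{long}
There is a constant $\lambda$ such that, if $Q$ is good and $o\notin B(y_Q,9d)$, then $B(y_Q,d+3R)$ contains at most $\lambda R^{5/4}$ long edges.
\end{lemma}

\begin{proof}
Take a maximal set of vertices of $B(y_Q,2d)$ at mutual $T$-distances greater than $\ell/2$. By \eqref{vol} it has at most $C/\theta'$ elements. Given a long edge $e$, walk $\lfloor\ell\rfloor$ steps from each of its ends along its path. The two vertices reached are within $T$-distance $\ell/2$ of elements $a,b$ of our set. All the paths involved stay in $B(y_Q,3d)$, where $T$ has no cycle. So $e$ lies on the unique path from $a$ to $b$ in that square, and this path has at most $4\ell$ edges. Sum over the pairs $a,b$.
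\end{proof}

{\bf The upper bound.} We change the metric and use Markov type, a method employed for unimodular graphs by Lee \cite{Lee}. Call a long edge $e$ \emph{marked} if $B(e,3R)$ contains at most $\lambda R^{5/4}$ long edges, and the component of $e$ has at least $\theta'R^2$ vertices in $B(e,R)$. This rule is translation invariant. For $x,y\in W$, let $\Delta(x,y)$ be the number of marked edges on the path between them.

Let each endpoint of a marked edge send unit mass to every vertex of its component within distance $R+1$. Such an endpoint sends at least $\theta'R^2$ in total. The origin receives at most $2\lambda R^{5/4}$, and it receives nothing unless $\rho\ge R/3$. By Lemmas \ref{mtp} and \ref{wall}(a),
\[
\PP(o\text{ is an endpoint of a marked edge})\le CR^{5/4-2-1/4}=C/R .
\]

Naor, Peres, Schramm and Sheffield \cite{NPSS} proved that weighted trees have Markov type $2$. That is, if a finite stationary reversible chain is mapped into a weighted tree, then its mean square displacement after $j$ steps is at most $Cj$ times that after one step, where $C$ is an absolute constant. Apply this to $(W,\Delta)$, with a uniform starting point and time steps $t/j$, and let $j\to\infty$. By Lemma \ref{mtp}, after averaging over $T$ the uniform starting point may be replaced by $o$. Hence
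\begin{equation}\label{type}
\E\,\Delta(o,X_t)^2\le Ct/R=CR^{9/4}.
\end{equation}

Let $r\ge100d$, and suppose that $\mathcal B_r$ does not occur. Let $x\in W$ with $|x|\ge5r$. The path from $o$ to $x$ meets at least $r/(10d)$ good cells while crossing $\{2r\le|y|\le3r\}$. From a vertex in such a cell $Q$, the next $\lfloor\ell\rfloor$ edges of the path stay in $B(y_Q,d)$. They are long, and they are marked by Lemma \ref{long} and \eqref{vol}. An edge is counted for at most nine cells, so $\Delta(o,x)\ge c\,rR^{1/4}$.

Apply this with $r=r_j=100\cdot2^jd$ when $5r_j\le|X_t|<10r_j$. We obtain
\[
\E|X_t|^2\le\E\min(\rho,500d)^2+CR^{-1/2}\,\E\,\Delta(o,X_t)^2+\sum_{j\ge0}(10r_j)^2\,\PP(\mathcal B_{r_j}).
\]
By Lemma \ref{wall}(a), \eqref{type} and Lemma \ref{chain}, respectively, each of the three terms is at most $CR^{7/4}=Ct^{7/13}$.

\smallskip
{\bf The lower bound.} Call a vertex $x$ \emph{bulky} if $\#B_T(x,R^{5/4})\ge\theta'R^2$. Theorem \ref{tail} gives $\PP(\rho\ge5r)\ge cr^{-1/4}$. So if $r$ is a large enough fixed multiple of $d$, then with probability at least $cR^{-1/4}$ we have $\rho\ge5r$ and $\mathcal B_r$ fails.

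On this event $W$ has a vertex $x$ with $|x|\le3r+1$ in a good cell. The ball $B_T(x,\ell/4)$ then consists of at least $\theta'R^2$ bulky vertices of $W\cap B(o,4r)$. By Lemma \ref{mtp},
\[
cR^{7/4}\le\E\,\#\{\text{bulky vertices of }W\cap B(o,4r)\}\le CR^2\,\PP(o\text{ is bulky}).
\]

Fix $T$ with $o$ bulky. Let $p_t$ be the transition kernel of $X$, and put $\psi=p_{2t}(o,\cdot)$. There is $y\in B_T(o,R^{5/4})$ with $\psi(y)\le1/(\theta'R^2)$. By the spectral theorem, the Dirichlet energy of $\psi$ is at most $\psi(o)/(2t)$. The Cauchy--Schwarz inequality along the path from $o$ to $y$ gives
\[
(\psi(o)-\psi(y))^2\le R^{5/4}\,\psi(o)/(2t)=\psi(o)/(2R^2).
\]
Thus $\sum_xp_t(o,x)^2=\psi(o)\le CR^{-2}$. By Cauchy--Schwarz again, $X_t$ lies in $B(o,aR)$ with probability at most $\frac12$ if $a$ is a small constant. Therefore
\[
\E|X_t|^2\ge cR^2\,\PP(o\text{ is bulky})\ge cR^{7/4}=ct^{7/13}.
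\]
This completes the proof of Theorem \ref{diff}. \hfill$\square$

\section{Concluding Remarks}

Gliding entered our arguments in three ways. It identified the cage with a tree (Theorem \ref{web}). Shifting along its paths made the vacancy a uniformly chosen point of the cage (Lemma \ref{mtp}), which kept the wall away from the vacancy and provided the stationarity behind Theorem \ref{diff}. And gliding from a system of lines produced the independent summands that turn the tail exponent $1/8$ into the local exponent $9/8$.

Our proof does not evaluate $\kappa$, and Theorem \ref{diff} determines the mean square displacement only up to constant factors. We expect $t^{-7/13}\E|X_t|^2$ to converge. On the triangular lattice, the simulations in \cite{J} indicate that the size of the cage has an exponential tail. The parity argument of Section 3 is not available there, and our methods do not address that case.

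\end{document}
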